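\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\noindent{\bf proof:}\par}{\ $\square$\bigskip}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\sys}{\mathop{\rm sys}}
\newcommand{\area}{\mathop{\rm area}}

\begin{document}
\sloppy

\begin{center}
{\large\bf Weil--Petersson volumes and the slope of the moduli space of curves}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{20pt}
\begin{center}
{\bf Abstract}
\end{center}
\begin{quote}
We show that the infimum of the slopes of effective divisors on $\Mb_g$ is asymptotic to $48\pi^2/(\log g)^2$. In particular it tends to zero, and the weak slope conjecture is false. The divisors come from a dimension count in which the dimensions are Weil--Petersson volumes. The matching lower bound comes from counting hyperbolic surfaces without short geodesics.
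\end{quote}

\vspace{20pt}

\section{Introduction}

Write
\begin{equation}\label{eqV}
V_{g,n}(L_1,\dots,L_n)=\int_{\Mb_{g,n}}\exp\Big(2\pi^2\kappa+\frac12\sum_{i=1}^n L_i^2\psi_i\Big),\qquad \kappa=\kappa_1,
\end{equation}
for the Weil--Petersson volumes \cite{M2}, and put $V_{g,n}=V_{g,n}(0,\dots,0)$ and $V_g=V_{g,0}$. They are computed by Mirzakhani's recursion \cite{M1}. Eynard and Orantin \cite{EO} recognized in it the recursion of matrix models, and derived a formula for $V_g$. The class $\kappa=12\lambda-\delta$ is ample on $\Mb_g$, so $V_g$ counts the sections of its high powers. These sections are modular forms on the moduli space of curves. We use the volumes to find out how fast such forms can vanish on the boundary $\delta=\delta_0+\dots+\delta_{\lfloor g/2\rfloor}$.

This is measured by the {\em slope} of $\Mb_g$, and by its variant for the divisor $\delta_0$ of irreducible nodal curves:
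\begin{equation}
s_g=\inf\{s>0:\ s\lambda-\delta\ \text{is effective}\},\qquad
s_g^0=\inf\{s>0:\ s\lambda-\delta_0\ \text{is effective}\}.
\end{equation}
Clearly $s_g^0\le s_g$. Harris and Morrison \cite{HM} conjectured that $s_g\ge 6+12/(g+1)$. Counterexamples were found by Farkas and Popa \cite{FP} and by Farkas \cite{Fa}. To our knowledge, however, every divisor found so far has slope larger than $6$, and the best lower bounds are of order $1/g$. For instance, Pandharipande \cite{Pa} obtained $60/(g+4)$. The {\em weak slope conjecture} asserts that $s_g$ has a positive lower bound independent of $g$, the usual candidate being $6$. See \cite{CFM} for a survey of this question.

We determine the asymptotics of the slope, including the constant.

\begin{theorem}\label{thmain}
As $g\to\infty$,
\begin{equation}
\boxed{\ s_g\sim s_g^0\sim\frac{48\pi^2}{(\log g)^2}\ }
\end{equation}
In particular, for all large $g$ there are effective divisors of slope less than $6$.
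\end{theorem}

Here is the picture behind the proof. Formula (\ref{eqV}) suggests that vanishing to order $t$ on the boundary, per unit of $\kappa$, amounts to forbidding closed geodesics shorter than $L=2\pi\sqrt t$. A random surface is expected to have roughly $e^L$ such geodesics (compare \cite{MP}). One can forbid them as long as this number is small compared with the dimension of moduli space. This gives $L\approx\log g$, and the slope of $\kappa-t\delta$ is then $12/(1+t)\approx48\pi^2/(\log g)^2$.

Throughout, $\Mb_{g,n}$ is the moduli stack over $\mathbb C$. A real divisor class is {\em effective} if it is a nonnegative combination of prime divisors, and {\em pseudo-effective} if it is a limit of effective classes. The sum of a pseudo-effective class and an ample class is effective. The letters $c,C$ denote positive constants independent of $g$.

\section{Divisors of small slope}

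Modular forms with prescribed vanishing were obtained by a dimension count by Tai \cite{Tai}, on the moduli space of abelian varieties. On $\Mb_g$ we count along a stratum of large codimension, with the iterated orders of vanishing familiar from Okounkov bodies \cite{LM}. Schumacher and Trapani \cite{ST} related slopes and volumes in the opposite direction, using divisors to bound volumes.

We need the following standard facts \cite{ACG}. The class $\kappa$ is ample on $\Mb_{g,n}$, and the $\psi_i$ are nef. The forgetful map $f:\Mb_{g,n}\to\Mb_{g,n-1}$ satisfies
\begin{equation}\label{eqforget}
\begin{gathered}
\kappa=f^*\kappa+\psi_n,\qquad \delta_0=f^*\delta_0,\qquad \psi_n\psi_i=\psi_nf^*\psi_i\quad(i<n),\\
f_*\psi_n=2g-3+n,\qquad f_*\psi_n^2=\kappa .
\end{gathered}
\end{equation}
Let $\xi$ be the gluing map onto a boundary divisor $\Delta$. Then $\xi^*\kappa=\kappa$ and $\xi^*\lambda=\lambda$ (summed over the factors), $\xi^*\psi_i=\psi_i$, and
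\begin{equation}\label{eqglue}
\xi^*\Delta=E-\psi'-\psi''.
\end{equation}
Here $\psi',\psi''$ belong to the two glued points, and $E$ is the effective divisor cut out by the other branches of $\Delta$. If $\Delta=\delta_0$, then $E$ contains $\delta_0$.

On the volumes we use the following bounds of Mirzakhani \cite[\S3]{M3},
\begin{equation}\label{eqMir}
V_{g,n}(L_1,\dots,L_n)\le e^{(L_1+\dots+L_n)/2}\,V_{g,n},\qquad V_{g-1,n+4}\le V_{g,n+2}\quad(n\ge0),
\end{equation}
and of Mirzakhani and Zograf \cite[Theorem 1.2]{MZ},
\begin{equation}\label{eqMZ}
c\le\frac{\sqrt g\ V_{g,n}}{(2g-3+n)!\,(4\pi^2)^{2g}}\le C\qquad(g\ge2,\ n=0,1,2).
\end{equation}

Given $L>0$, we always write $T=L^2/4\pi^2$. Let $g\ge3$ and $d=3g-3+n$. Consider on $\Mb_{g,n}$ the line bundles $\cL=k\kappa+\sum b_i\psi_i$ with $0\le b_i\le kT$. For large $k$ their higher cohomology vanishes, by Kodaira's theorem for orbifolds. The generic stabilizer is trivial, so Riemann--Roch \cite{Ka} gives $h^0(\cL)=\cL^d/d!+O(k^{d-1})$, uniformly in the $b_i$. By (\ref{eqV}) and (\ref{eqMir}), as $k\to\infty$ with $g,n,L$ fixed,
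\begin{equation}\label{eqRR}
\begin{aligned}
h^0(k\kappa)&=(k/2\pi^2)^d\,V_{g,n}+O(k^{d-1}),\\
h^0(\cL)&\le (k/2\pi^2)^d\,e^{nL/2}\,V_{g,n}+O(k^{d-1}).
\end{aligned}
\end{equation}

\begin{lemma}\label{lemcount}
Let $L$ be larger than an absolute constant, let $m\ge2L^2e^L$ and $g\ge3$. Then the class $T^{-1}\kappa+\psi_1+\dots+\psi_{2m}-\delta_0$ is pseudo-effective on $\Mb_{g,2m}$.
\end{lemma}

\begin{proof}
For $0\le j\le m$ put $Y_j=\Mb_{g+m-j,2j}$, and let $\xi_j:Y_j\to Y_{j-1}$ glue the last two points. For nonnegative integers $b=(b_1,\dots,b_j)$ define on $Y_j$
\[
\cL_b=k\kappa+\sum_{i=1}^jb_i(\psi_{2i-1}+\psi_{2i}).
\]
We construct subspaces $W_b\subset H^0(Y_j,\cL_b)$, starting from $W_\emptyset=H^0(Y_0,k\kappa)$.

Suppose that $F\in W_b$ vanishes to order at least $\beta$ along $\delta_0$. View it as a section of $\cL_b-\beta\delta_0$ and pull it back by $\xi_{j+1}$. By (\ref{eqglue}), the result is a section of $\cL_{(b,\beta)}$ which again vanishes to order at least $\beta$ along $\delta_0$. It is zero exactly when the order of $F$ exceeds $\beta$. Let $W_{(b,\beta)}$ be the space of sections obtained in this way.

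These spaces are the graded pieces of the filtration of $W_b$ by order of vanishing. Also $W_{(b,\beta)}=0$ for $\beta<b_j$, since all elements of $W_b$ vanish to order at least $b_j$. Therefore
\begin{equation}\label{eqgraded}
h^0(Y_0,k\kappa)=\sum_{b_1\le\dots\le b_m}\dim W_b .
\end{equation}

Suppose that for every $k$, only sequences with $b_m\le kT$ contribute. There are $(kT)^m/m!+O(k^{m-1})$ such nondecreasing sequences. Apply (\ref{eqRR}) to both sides of (\ref{eqgraded}) and let $k\to\infty$. Since $2\pi^2T=L^2/2$, we find
\[
V_{g+m}\le\frac{(L^2e^L/2)^m}{m!}\,V_{g,2m}\le (e/4)^m\,V_{g,2m}.
\]
But $V_{g,2m}\le V_{g+m-1,2}\le CV_{g+m}$ by (\ref{eqMir}) and (\ref{eqMZ}). This is a contradiction when $L$, and hence $m$, is large.

So $W_b\ne0$ for some $k$ and some $b_1\le\dots\le b_m$ with $b_m>kT$. The class $b_m^{-1}\cL_b-\delta_0$ is then effective on $Y_m$. The class in the statement is obtained from it by adding a nef class.
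\end{proof}

\begin{lemma}\label{lemforget}
If $A\kappa+\psi_1+\dots+\psi_n-\delta_0$ is pseudo-effective on $\Mb_{g,n}$, then $A'\kappa-\delta_0$ is pseudo-effective on $\Mb_g$, where
\[
1+A'=(1+A)\Big(1+\frac n{2g-2}\Big).
\]
\end{lemma}

\begin{proof}
Call the given class $D$. The class $f_*(\psi_nD)$ is pseudo-effective, because $\psi_n$ is a limit of ample classes. With $\nu=2g-3+n$, formulas (\ref{eqforget}) give
\[
\frac1\nu f_*(\psi_nD)=\Big(A+\frac{1+A}{\nu}\Big)\kappa+\psi_1+\dots+\psi_{n-1}-\delta_0 .
\]
Thus forgetting a point multiplies $1+A$ by $(\nu+1)/\nu$. The product of these factors telescopes.
\end{proof}

It remains to treat the other boundary divisors.

\begin{lemma}\label{lemsep}
Fix $K>1$ and $0<\eta<1$, and let $g$ be large. If $12\lambda-t\delta_0$ is effective on $\Mb_g$ and $K^{-1}\le t/(\log g)^2\le K$, then $12\lambda-(1-\eta)t\delta$ is effective.
\end{lemma}

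\begin{proof}
Fix an integer $p\ge2$ with $\eta p^2\ge\pi^2K$. We use one divisor for the $\delta_i$ with $i\le p$, and another for $i>p$.

Take an effective divisor of class $12\lambda-t\delta_0$ and remove its boundary components. What remains is an effective divisor $D_1$ of class $12\lambda-\sum b_i\delta_i$, with $b_0\ge t$ and all $b_i\ge0$. Let $1\le i\le p$. Attaching a general pointed curve of genus $g-i$ gives a map $\Mb_{i,1}\to\Mb_g$ whose image is not contained in $D_1$. Hence $12\lambda+b_i\psi-b_0\delta_0$ is effective on $\Mb_{i,1}$.

As in \cite{Pa}, we intersect this class with $\psi^{3i-3}$. The result is nonnegative since $\psi$ is nef. Kontsevich's theorem \cite{Ko} and the string equation give
\[
\int_{\Mb_{i,1}}\psi^{3i-2}=\frac1{24^i\,i!},\qquad
\int_{\Mb_{i,1}}\delta_0\,\psi^{3i-3}=\frac12\langle\tau_{3i-3}\tau_0^2\rangle_{i-1}=\frac{12\,i}{24^i\,i!}.
\]
So $b_i\ge12\,i\,b_0-C_i$, where $C_i$ depends only on $i$. For large $g$ it follows that $b_i\ge t$ for all $i\le p$.

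Now let $L=2p\log g$, so that $\eta T\ge t$. We ask a section of $k\kappa$ to vanish to order at least $kT$ along $\delta_i$. By (\ref{eqglue}), the number of linear conditions is at most
\[
\sum_{0\le b<kT}h^0(\Mb_{i,1},k\kappa+b\psi)\ h^0(\Mb_{g-i,1},k\kappa+b\psi).
\]
Sum over $i>p$, divide by $h^0(\Mb_g,k\kappa)$ and let $k\to\infty$. By (\ref{eqRR}) and (\ref{eqMZ}), the result is at most
\[
\frac{L^2e^L}2\sum_{p<i\le g/2}\frac{V_{i,1}V_{g-i,1}}{V_g}
\le\frac{CL^2g^{2p}}{g}\sum_{p<i\le g/2}\binom{2g-4}{2i-2}^{-1}=O(L^2/g).
\]
This is less than $1$ for large $g$. So there is an effective divisor $D_2$ of class $\kappa-T\sum_{i>p}\delta_i$. The divisor $(1-\eta)D_1+\eta D_2$ has class $12\lambda-\sum b_i'\delta_i$ with all $b'_i\ge(1-\eta)t$.
\end{proof}

\begin{theorem}\label{thupper}
As $g\to\infty$ we have $s_g\le(48\pi^2+o(1))/(\log g)^2$.
\end{theorem}

\begin{proof}
Take $L=\log g-5\log\log g$ and $m=\lceil2L^2e^L\rceil=O(g/(\log g)^3)$. By Lemmas \ref{lemcount} and \ref{lemforget}, the class $A'\kappa-\delta_0$ is pseudo-effective on $\Mb_g$, with
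\[
A'=\frac1T+O\Big(\frac mg\Big)=\frac{4\pi^2+o(1)}{(\log g)^2}.
\]
Since $\kappa$ is ample, $\kappa-t\delta_0$ is effective for $0<t<1/A'$. Adding $\delta$ shows that $12\lambda-t\delta_0$ is effective. Now apply Lemma \ref{lemsep} with $\eta$ arbitrarily small.
\end{proof}

\section{The lower bound}

We show that a divisor of small slope forces the existence of many hyperbolic surfaces with large systole. Here the systole $\sys(X)$ is the length of a shortest closed geodesic of $X$. We look at a point where the norm of a modular form is largest. This is a classical device for Siegel modular forms, where Hermite's constant plays the role of the systole; see \cite{PY}.

We use two results of Wolpert \cite{W85,W86,W90}. First, $\kappa$ has a continuous hermitian metric on $\Mb_g$, smooth on $\mathcal M_g$, whose Chern form is the Weil--Petersson symplectic form divided by $2\pi^2$. Explicitly, let $F$ be a section of $k\kappa$, and let $X_s$ be a holomorphic family of smooth curves. Suppose that its tangent vector at $s$ is the harmonic Beltrami differential $\mu$. Then, away from the zeros of $F$, we have $\partial_s\partial_{\bar s}\log\|F\|^2=-\frac k\pi\int|\mu|^2dA$, where $dA$ is the hyperbolic area. The harmonic representative has the smallest $L^2$ norm, so for {\em any} representative $\mu$,
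\begin{equation}\label{eqcurv}
\frac1k\,\partial_s\partial_{\bar s}\log\|F(X_s)\|^2\ge-\frac1\pi\int_{X_s}|\mu|^2\,dA .
\end{equation}
Second, let $X$ tend to a nodal curve, and let $q_1,\dots,q_\nu$ be the plumbing parameters. They are local equations for the branches of $\delta$, and
\begin{equation}\label{eqplumb}
\max_i\log(1/|q_i|)\sim2\pi^2/\sys(X).
\end{equation}

\begin{lemma}\label{lemmax}
Let $L$ be larger than an absolute constant, and let $4\pi^2t>L^2$. Let $F$ be a nonzero section of $k\kappa$ on $\Mb_g$ vanishing to order at least $kt$ along every $\delta_i$. Then $\|F\|$ attains its maximum at a smooth curve of systole at least $L-1$.
\end{lemma}

\begin{proof}
Let $M(X)$ be the largest modulus (height divided by circumference) of an essential annulus embedded in $X$. The supremum is attained, by a normal family argument. The function $M$ is continuous, by quasiconformal distortion of moduli. Comparison with the annular covers gives $M(X)\le\pi/\sys(X)$.

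Put $M_0=\pi/L$, choose $\beta>1$ with $\beta L^2<4\pi^2t$, and define
\[
G(M)=\pi\beta\,\frac{\max(M-M_0,0)^2}{M_0^2\,M},\qquad
\Phi(X)=\frac1k\log\|F(X)\|^2+G(M(X)).
\]
The function $G$ is nondecreasing, and $G''=2\pi\beta/M^3$ for $M>M_0$. We have $G(M(X))\le\beta L^2/\sys(X)$. By (\ref{eqplumb}), near the boundary the first term of $\Phi$ is at most $-(4\pi^2t-o(1))/\sys(X)$. So $\Phi$ tends to $-\infty$ at the boundary, and it attains its maximum at a smooth curve $X$.

Suppose that $M=M(X)>M_0$. Embed the cylinder $\{x+iy:0<y<M\}/\mathbb Z$ in $X$ as an essential annulus. The cylinder has its own hyperbolic area form $\rho\,dx\,dy$, with $\rho=(\pi/M)^2\sin^{-2}(\pi y/M)$. By the Schwarz lemma this dominates the area form of $X$. Let $\mu=\rho^{-1}$ on the cylinder and $\mu=0$ elsewhere. Then
\[
\int_X|\mu|^2dA\le I:=\int_0^M\rho^{-1}dy=\frac{M^3}{2\pi^2}.
\]
For small $s\in\mathbb C$, let $X_s$ be the deformation of $X$ with Beltrami coefficient $s\mu$. A holomorphic coordinate on the deformed cylinder is $x+i\int_0^y\frac{1-s\mu}{1+s\mu}\,dy$. Its modulus is therefore
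\[
m(s)={\rm Re}\int_0^M\frac{1-s\mu}{1+s\mu}\,dy .
\]
This function is harmonic, with $m(0)=M$ and $\partial_sm(0)=-I$.

Since $m(s)\le M(X_s)$, the function $\frac1k\log\|F(X_s)\|^2+G(m(s))$ has a local maximum at $s=0$. By (\ref{eqcurv}), its derivative $\partial_s\partial_{\bar s}$ there is at least
\[
-\frac I\pi+G''(M)I^2=(\beta-1)\frac I\pi>0,
\]
a contradiction. Hence $M(X)\le M_0$. Since $G\ge0$ and $G(M(X))=0$, the curve $X$ also maximizes $\|F\|$.

Finally, let $\gamma$ be a shortest closed geodesic of $X$, of length $\ell$. Two distinct lifts of $\gamma$ at distance $d$ give a noncontractible loop of length at most $d+\ell/2$. So $d\ge\ell/2$, and $\gamma$ has an embedded collar of half-width $\ell/4$. Computing the modulus of this collar gives
\[
\frac2\ell\arctan\sinh(\ell/4)\le\frac\pi L .
\]
For large $L$ this forces first $\ell\ge L/2$, and then $\ell\ge L(1-Ce^{-L/8})\ge L-1$.
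\end{proof}

Let $\cN_g(L)$ be the smallest size of a list of Riemann surfaces with the following property: every closed surface of genus $g$ and systole at least $L$ has a $2$-quasiconformal map onto a member of the list.

\begin{lemma}\label{lemmany}
Fix a rational $0<\eta<1$, and let $g\ge3$. Suppose that $\kappa-t\delta$ is effective, that $L$ is larger than an absolute constant, and that $4\pi^2(1-\eta)t>L^2$. Then
\[
\cN_g(L-1)\ge c^g\,g^{2g},
\]
where $c>0$ depends only on $\eta$.
\end{lemma}

\begin{proof}
After decreasing $t$ slightly, there is a nonzero section $F_0$ of some $k_0\kappa$ vanishing to order at least $k_0t$ on the boundary. For sufficiently divisible $k$ put
\[
W=F_0^{(1-\eta)k/k_0}\cdot H^0(\eta k\kappa)\subset H^0(k\kappa).
\]
With $N=3g-3$, formula (\ref{eqRR}) gives $\dim W\sim(\eta k/2\pi^2)^NV_g$.

Take a list of size $\cN_g(L-1)$, and let $F\in W$ be nonzero. By Lemma \ref{lemmax}, $\|F\|$ is maximal at some $X$ of systole at least $L-1$. So there is a Beltrami differential $\mu$ on $X$ with $\|\mu\|_\infty\le1$ such that the deformation $X_s$ with coefficient $s\mu$ belongs to the list for some $s=s_0$, $|s_0|\le1/3$.

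We claim that $F$, lifted to Teichm\"uller space, vanishes to order $d\le2gk$ at $X_{s_0}$. We may assume $s_0\ne0$, since $F(X)\neq0$. The tangent vector of the family at $s$ has a representative of sup norm at most $1/(1-|s|^2)$. By (\ref{eqcurv}) the function
\[
\log\|F(X_s)\|^2-4(g-1)k\log(1-|s|^2)
\]
is therefore subharmonic on the unit disc. Apply Jensen's formula on the circle $|s|=2/3$, and use $\|F(X_s)\|\le\|F(X)\|$. This gives $2d\log2\le4(g-1)k\log(9/5)$, which proves the claim.

Thus an element of $W$ is determined by its jets of order $2gk$ at the members of the list, each lifted once to Teichm\"uller space. So $\dim W\le\cN_g(L-1)\binom{N+2gk}N$. Letting $k\to\infty$ gives
\[
\cN_g(L-1)\ge N!\,\Big(\frac\eta{4\pi^2g}\Big)^NV_g ,
\]
and (\ref{eqMZ}) finishes the proof.
\end{proof}

Beyond systole $\log g$ there are not that many surfaces.

\begin{proposition}\label{propfew}
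For every $0<\epsilon<1$ there is $c>0$ such that, for large $g$,
\[
\cN_g\big((1+\epsilon)\log g\big)\le g^{2g}\exp\big(-c\,g\,(\log g)^{1/4}\big).
\]
\end{proposition}

This is proved in the appendix. We can now finish the proof of Theorem \ref{thmain}.

\medskip
\begin{proof}
By Theorem \ref{thupper} and $s_g^0\le s_g$, only the lower bound for $s_g^0$ is left. If it fails, there is $\beta>1$ such that $12\lambda-t\delta_0$ is effective with $t=\beta(\log g)^2/4\pi^2$, for infinitely many $g$. Choose $\epsilon$ and a rational $\eta$ in $(0,1)$ with $(1+\epsilon)^2<(1-\eta)^2\beta$.

By Lemma \ref{lemsep}, the class $\kappa-((1-\eta)t-1)\delta$ is effective when $g$ is large. Lemma \ref{lemmany}, with $L=1+(1+\epsilon)\log g$, gives $\cN_g((1+\epsilon)\log g)\ge c^gg^{2g}$. This contradicts Proposition \ref{propfew}.
\end{proof}

\subsection{Applications}

\begin{corollary}
Let $\epsilon>0$. The following hold for all large $g$.
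\begin{enumerate}
\item Every family of stable curves of genus $g$ over a smooth projective connected curve, one of whose fibers is general in moduli, satisfies $\deg\delta\le\frac{48\pi^2+\epsilon}{(\log g)^2}\deg\lambda$.
\item Consider a Siegel cusp form for $Sp(2g,\mathbb Z)$, of weight $a$ and order of vanishing $b$ at the boundary. If $a/b\le\frac{48\pi^2-\epsilon}{(\log g)^2}$, then it vanishes on all Jacobians.
\item There is a closed hyperbolic surface of genus $g$ with systole at least $(1-\epsilon)\log g$.
\end{enumerate}
\end{corollary}

\begin{proof}
For 1, the family is not contained in the divisor given by Theorem \ref{thupper}, so it meets that divisor nonnegatively. For 2, the form pulls back to a section of $a\lambda-b\delta_0$, and $a/b<s_g^0$. For 3, apply Lemma \ref{lemmax} to a section given by Theorem \ref{thupper}.
\end{proof}

For comparison with the last statement, Buser and Sarnak \cite{BS} obtain the constant $4/3$ along special sequences of genera, and Liu and Petri \cite{LP} obtain $2/9$ in all genera.

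\section{Conclusion}

The slope of $\Mb_g$ is governed by the length $\log g$. Below this length, the Weil--Petersson volumes provide modular forms which live on surfaces without short geodesics. Above it, such surfaces are too few to carry them.

The proof of existence is a dimension count, and it exhibits no divisor explicitly. We do not know a geometric description of any divisor of slope less than $6$, nor the first genus in which one occurs.

\appendix
\section{Counting surfaces of large systole}

We prove Proposition \ref{propfew}. Surfaces are encoded by triangulations, as in the count of Fletcher, Kahn and Markovic \cite{FKM}, where the order $g^{2g}$ appears. We reveal all but a small fraction of the gluings, and show that the absence of short geodesics restricts the remaining ones. The last step uses the method of Kleitman and Winston \cite{KW}, which they introduced to count graphs without $4$-cycles.

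Fix $0<\epsilon<1$. Constants may depend on $\epsilon$, and $g$ is large. Put
\[
\Lambda=\log g,\quad R=10\log\Lambda,\quad r=\Big(\frac12+\frac\epsilon4\Big)\Lambda,\quad
\alpha=\Lambda^{-3/4},\quad j=\lceil\alpha g\rceil,\quad\sigma=\frac\epsilon{20}.
\]
All surfaces below have genus $g$ and systole at least $(1+\epsilon)\Lambda$. In particular, balls of radius $r+10R$ are embedded. All estimates are uniform in the surface.

\subsection*{Triangulations and codes}

Choose a maximal $R$-separated set $P\subset X$. Comparing areas gives $|P|\le Cge^{-R/2}=Cg\Lambda^{-5}$. The Delaunay cells of $P$ are convex polygons inscribed in circles of radius at most $R$. Cut them into triangles along diagonals. We obtain a geodesic triangulation with
\[
n=4g-4+2|P|
\]
triangles, whose sides have lengths in $[R,2R]$.

Let $a_1,a_2,a_3$ be the side lengths of a triangle, and let $h$ be half their sum. Since the triangle is inscribed in a circle, the numbers $\sinh(a_i/2)$ satisfy the triangle inequality. Hence $a_1\le\max(a_2,a_3)+\log4$, and so $a_2+a_3-a_1\ge R-\log4$. The angle $\theta$ opposite to $a_1$ satisfies
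\[
\sin^2\frac\theta2=\frac{\sinh(h-a_2)\sinh(h-a_3)}{\sinh a_2\,\sinh a_3}\le Ce^{-R}.
\]
So every triangle has area $\pi-o(1)$, and every vertex has degree at least $c\Lambda^5$.

Give each triangle the barycentric coordinates $u$ of the hyperboloid model. Let $\Gamma$ be the matrix of hyperbolic cosines of the distances between its vertices. The metric is
\[
\frac{(u^t\Gamma\,du)^2-(u^t\Gamma u)(du^t\Gamma\,du)}{(u^t\Gamma u)^2}.
\]
Its coefficients, and their derivatives in the $a_i$, are at most $e^{CR}$ in absolute value. Its determinant is $\det\Gamma/(u^t\Gamma u)^3\ge e^{-CR}$, because $\det\Gamma=4\sinh h\prod_i\sinh(h-a_i)\ge1$. So there is a constant $C_1$ with the following property. If corresponding sides of two such triangles differ in length by at most $e^{-C_1R}$, then the map preserving barycentric coordinates is $(1+1/\Lambda)$-bi-Lipschitz. These maps agree along common sides.

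Number the triangles, and number the sides of each one in cyclic order. The {\em code} of $X$ consists of the lengths of the $3n$ sides, rounded down to multiples of $e^{-C_1R}$, together with the perfect matching of the sides given by the gluing. Two surfaces with the same code are $2$-quasiconformally equivalent.

Let $Q_n$ be the number of codes with $n$ triangles that occur. A renumbering of the triangles which preserves a code is determined by the image of one triangle. Thus each surface has at least $(n-1)!$ codes, and
\begin{equation}\label{eqcodes}
\cN_g((1+\epsilon)\Lambda)\le\sum_n\frac{Q_n}{(n-1)!},\qquad 4g-4\le n\le4g+Cg\Lambda^{-5}.
\end{equation}

\subsection*{Hiding some edges}

An edge of the triangulation is a matched pair of sides.

\begin{lemma}\label{lemhide}
For each triangulated surface as above, there are sets of edges $\cH'\subset\cH$ with $|\cH'|=j$ such that:
\begin{enumerate}
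\item every vertex belongs to at least $9$ edges of $\cH$;
\item for each side $x$ of an edge of $\cH'$, there is a point $p_x$ inside the triangle of $x$ with
\[
\area B_x\ge g^{-o(1)}e^{r/2}.
\]
Here $B_x$ is the set of points joined to $p_x$ by a geodesic segment of length at most $r/2$ disjoint from $\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s_0=\sqrt\Lambda$. The edges have total length $O(Rg)$. By Crofton's formula, a Liouville random geodesic segment of length $s$ crosses $O(Rs)$ edges on average. Call a unit vector {\em tame} if its geodesic crosses at most $R^2s$ edges up to time $s$, both for $s=s_0$ and for $s=r/2$. By Markov's inequality, all but a fraction $O(1/R)$ of the unit vectors are tame.

The triangles have comparable areas. So all but $o(g)$ of them contain an interior point at which at least three quarters of the directions are tame. Hence all but $o(g)$ edges have such a point in both adjacent triangles.

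Put each edge in $\cH$ independently with probability $\alpha$. The degrees are at least $c\Lambda^5$, so Chernoff's inequality shows that property 1 holds with probability $1-o(1)$.

Fix an edge $e$ as above, a side $x$ of it, and the corresponding point $p_x$. The edge $e$ subtends an angle less than $\pi$ at $p_x$. So the set $\Theta$ of tame directions at $p_x$ which do not leave the triangle through $e$ has measure at least $\pi/2$. Consider the rays of length $r/2$ in these directions. They lie, together with all edges they meet, in an embedded ball. Each of them misses $e$ and crosses any other edge at most once.

Let $Z$ be the measure of the set of directions in $\Theta$ whose ray misses $\cH$. Each ray misses $\cH$ with probability at least
\[
\omega=\exp(-\alpha R^2r)=\exp\big(-O(\Lambda^{1/4}R^2)\big)=g^{-o(1)}.
\]
Thus $\mathbb EZ\ge\pi\omega/2$.

Take two rays forming an angle $\theta\ge e^{5R-s_0}$. Two points, one on each ray and both at distance at least $s_0-2R$ from $p_x$, are at a distance $d$ with
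\[
\sinh(d/2)\ge\sinh(s_0-2R)\sin(\theta/2)\ge ce^{3R}.
\]
So $d>2R$. Since edges have length at most $2R$, an edge meeting both rays meets them before time $s_0$. There are at most $R^2s_0$ such edges. It follows that
\[
\mathbb EZ^2\le(1-\alpha)^{-R^2s_0}(\mathbb EZ)^2+Ce^{5R-s_0}=(1+o(1))(\mathbb EZ)^2,
\]
because $\alpha R^2s_0\to0$ and $e^{5R-s_0}=o(\omega^2)$. By Chebyshev's inequality, $Z\ge\omega$ with probability $1-o(1)$. In that case $\area B_x\ge\omega(\cosh(r/2)-1)$.

Call $e$ {\em good} if $Z\ge\omega$ for both of its sides. This event is independent of the event $e\in\cH$. So the expected number of edges of $\cH$ which are not good is $o(\alpha g)$. On the other hand, $|\cH|=(6+o(1))\alpha g$ with probability $1-o(1)$. We can therefore choose $\cH$ satisfying property 1 and containing $j$ good edges. These form $\cH'$.
\end{proof}

Equip each numbered triangulated surface with such $\cH$, $\cH'$ and $p_x$. Its {\em partial code} consists of the rounded lengths, the set of sides belonging to $\cH$, the set $S$ of the $2j$ sides belonging to $\cH'$, and the matching of the sides outside $S$. For given $n$, the number of partial codes is at most
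\begin{equation}\label{eqpartial}
e^{CRg}\,g^{3n/2-j}.
\end{equation}

\subsection*{Conflicts}

Fix a partial code, and one surface $X_0$ which realizes it. We define a graph using the points $p_x$ and the sets $B_x$ of $X_0$. Put
\[
w(x,x')=\area(B_x\cap B_{x'}),\qquad x,x'\in S.
\]
Two distinct elements $(x,y)$ and $(x',y')$ of $S\times S$ are {\em in conflict} if $w(x,x')\,w(y,y')>0$.

\begin{lemma}\label{lemindep}
Let $X$ be any surface with this partial code. Write each edge of its set $\cH'$ as an ordered pair of sides. Then no two of these $j$ pairs are in conflict.
\end{lemma}

\begin{proof}
Suppose that the edges $e=(x,y)$ and $e'=(x',y')$ are in conflict. Then $X_0\setminus\cH$ contains paths of length at most $r$ from $p_x$ to $p_{x'}$ and from $p_{y'}$ to $p_y$. The partial codes agree, so there is a $(1+1/\Lambda)$-bi-Lipschitz map from $X_0\setminus\cH$ to $X\setminus\cH$. Transport the two paths to $X$, and join their ends across $e$ and across $e'$. We obtain a loop of length at most $2r+O(R)<\sys(X)$. It meets $\cH$ in exactly two points, crossing $e$ once and $e'$ once.

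This loop is contractible, so it lifts to a closed curve in the hyperbolic plane. Let $A$ be the finite set of lifted vertices around which the curve has odd winding number. A lift of an edge of $\cH$ has exactly one endpoint in $A$ if and only if it is crossed an odd number of times. So exactly two such edges leave $A$, and in particular $A$ is not empty.

But the lift of $\cH$ is a simple planar graph with all degrees at least $9$. At most $3|A|$ of its edges have both ends in $A$. Hence at least $9|A|-6|A|\ge3$ edges leave $A$, a contradiction.
\end{proof}

\begin{lemma}\label{lemdense}
Every $U\subset S\times S$ with $|U|\ge g^{2-\sigma}$ contains an element which is in conflict with at least $g^{1+\sigma}$ elements of $U$.
\end{lemma}

\begin{proof}
Let $d=d(p_x,p_{x'})$, the distance in $X_0$. We have $w(x,x')=0$ if $d>r$. If $d\le r$, we may compute in the hyperbolic plane, since $2r<\sys(X_0)$. With $o$ the midpoint of $p_x$ and $p_{x'}$, every point $z$ satisfies
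\[
\cosh d(z,p_x)+\cosh d(z,p_{x'})=2\cosh(d/2)\cosh d(z,o).
\]
So $\cosh d(z,o)\le2e^{(r-d)/2}$ on $B_x\cap B_{x'}$, and
\begin{equation}\label{eqlens}
w(x,x')\le Ce^{(r-d)/2}.
\end{equation}
The triangles have area $\pi-o(1)$ and diameter at most $2R$. So a ball of radius $D$ contains at most $Ce^{D+2R}$ of the points $p_{x'}$. Summing (\ref{eqlens}) over shells of width one gives, for $D\le r$,
\begin{equation}\label{eqrow}
\sum_{x':\ d(p_x,p_{x'})\le D}w(x,x')\le g^{o(1)}e^{(r+D)/2}.
\end{equation}

Consider the function $\sum_{(x,y)\in U}\mathbf 1_{B_x\times B_y}$ on $X_0\times X_0$. By Lemma \ref{lemhide}, its integral is at least $|U|g^{-o(1)}e^r$. The Cauchy--Schwarz inequality gives
\[
\sum_{(x,y),(x',y')\in U}w(x,x')\,w(y,y')\ge\frac{|U|^2e^{2r}}{g^{2+o(1)}}\ge|U|\,e^{2r}g^{-\sigma-o(1)}.
\]
By (\ref{eqrow}), the terms in which $d(p_x,p_{x'})$ or $d(p_y,p_{y'})$ is at most $r-4\sigma\Lambda$ contribute at most $|U|e^{2r}g^{-2\sigma+o(1)}$. This is negligible, and it includes the diagonal terms. By (\ref{eqlens}), each remaining term is at most $Cg^{4\sigma}$. Hence the number of ordered pairs in conflict is at least
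\[
|U|\,e^{2r}g^{-5\sigma-o(1)}=|U|\,g^{1+5\sigma-o(1)}\ge|U|\,g^{1+\sigma},
\]
where we used $e^{2r}=g^{1+10\sigma}$.
\end{proof}

\subsection*{End of the proof}

We count the sets $J\subset S\times S$ of size $j$ which contain no conflict. Fix an ordering of $S\times S$ to break ties. Given $J$, start from $U=S\times S$, and repeat the following step as long as $|U|\ge g^{2-\sigma}$. Let $u$ be the element of $U$ with the most conflicts in $U$. If $u\notin J$, delete $u$ from $U$. If $u\in J$, record $u$, and delete it together with all elements in conflict with it.

By Lemma \ref{lemdense}, at most $|S|^2/g^{1+\sigma}\le g^{1-\sigma}$ elements are recorded. The set of recorded elements determines the whole run, and hence the final $U$. The other elements of $J$ lie in this final $U$, which has fewer than $g^{2-\sigma}$ elements. So the number of sets $J$ is at most
\[
\exp\big(O(g^{1-\sigma}\Lambda)\big)\,\big(e\,g^{2-\sigma}/j\big)^j=e^{o(g)}\,g^{(1-\sigma)j}.
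\]

By Lemma \ref{lemindep}, this bounds the number of codes of surfaces with a given partial code. Together with (\ref{eqpartial}), it gives $Q_n\le e^{CRg}g^{3n/2-\sigma j}$. Finally, $(n-1)!\ge e^{-Cg}g^n$ and $g^{n/2}\le e^{o(g)}g^{2g}$ for the values of $n$ in (\ref{eqcodes}). Therefore
\[
\cN_g((1+\epsilon)\Lambda)\le g^{2g}\exp\big(CRg-\sigma j\Lambda\big)\le g^{2g}\exp\big(CRg-\sigma g\Lambda^{1/4}\big).
\]
Since $R=o(\Lambda^{1/4})$, Proposition \ref{propfew} follows. $\square$

\end{document}
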